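\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Spaces of type 2 without reflexive subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $q>2$, a separable Banach space $X$ of type $2$ and cotype $q$ is
constructed in which every infinite dimensional subspace has non separable
dual. In particular, a $B$-convex space need not contain an infinite
dimensional reflexive subspace, although it always has a superreflexive
spreading model. The space $X$ is the dual of a space $Z$ of cotype $2$ and
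type $q/(q-1)$, and no infinite dimensional quotient of a subspace of $Z$ is
reflexive or has the Radon--Nikod\'ym property. By Kwapie\'n's theorem, the
range $q>2$ is optimal.
\end{abstract}

\maketitle

\section*{Introduction}

This paper answers the following question in the negative: does every infinite
dimensional $B$-convex Banach space contain an infinite dimensional reflexive
subspace? Recall that a space is $B$-convex if it does not contain the spaces
$\ell^1_n$ uniformly or, equivalently, if it has non trivial type.

The question lies at the origin of the theory of spreading models, which
A. Brunel and L. Sucheston \cite{BS} introduced in their study of $B$-convex
spaces. Every Banach space has an unconditional spreading model, so
asymptotically it contains $c_0$, $\ell^1$ or a reflexive space. If the space
is $B$-convex, this spreading model even generates a superreflexive space.
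One then wants to know how much more regular the asymptotic structure can be
made, and how much of it is present in the space itself.

On the first point, E. Odell and Th. Schlumprecht \cite{OS2} found a space with
no $\ell^p$ or $c_0$ spreading model. S. A. Argyros, V. Kanellopoulos and
K. Tyros \cite{AKT} showed that neither iteration nor spreading models of
higher order repair this. On the second point, W. T. Gowers \cite{G1}
constructed a space containing no copy of $c_0$ or $\ell^1$ and no infinite
dimensional reflexive subspace. Further examples of this kind appear in
\cite{AAT} and \cite{AM}.

To our knowledge, it was not known whether this can happen in a $B$-convex
space, or even whether a $B$-convex space can be without infinite dimensional
superreflexive subspaces. It is already hard for a $B$-convex space to be non
reflexive. The first examples are due to R. C. James \cite{J1,J3}, and
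G. Pisier and Q. Xu \cite{PX} obtained, for every $q>2$, one of type $2$ and
cotype $q$. We show that with the same exponents non reflexivity can be
hereditary.

\begin{thm}\label{thmA}
For every $q>2$ there exists an infinite dimensional separable Banach space $X$
of type $2$ and cotype $q$ such that every infinite dimensional subspace of $X$
has non separable dual. In particular, $X$ has no infinite dimensional
reflexive subspace.
\end{thm}

A space of type $2$ and cotype $2$ is Hilbertian \cite{K}, so the exponents
cannot be improved. Our second result shows that passing to quotients as well
as subspaces does not help.

\begin{thm}\label{thmB}
For every $1<p<2$ there exists an infinite dimensional Banach space $Z$ of type
$p$ and cotype $2$, with separable dual, such that no infinite dimensional
quotient of a subspace of $Z$ is reflexive. Moreover, all these quotients fail
the point of continuity property and hence the Radon--Nikod\'ym property.
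\end{thm}

Both theorems come from one construction, with $X=Z^*$. A functional $f_t$ is
attached to each node $t$ of a countably branching tree. The norm of $x$ is the
$\ell^2$ norm of a sequence $\pi(x)$, the \emph{profile} of $x$, whose $l$-th
term measures the variation of $(f_t(x))_t$ over $2^l$ segments. In turn, the
functionals on the immediate successors of a node $s$ test whether $\pi(x)$ is
close to an asymptotic subset of $\ell^2$ assigned to $s$.

Several ingredients are known. Norms defined by segments go back to the James
tree space \cite{J2}, and along a single branch our weighted variation is a
form of the Pisier--Xu norm. The use of a coding tree together with nearly
orthogonal asymptotic sets comes from \cite{MR}, \cite{GM} and \cite{G1}. Such
sets exist in $\ell^2$ by the solution of the distortion problem \cite{OS1},
and implicit $\ell^2$-sums of seminorms were used in \cite{OS2}. V. Ferenczi
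obtained a uniformly convex hereditarily indecomposable space by interpolation
\cite{F1}, and treated quotients of subspaces in \cite{F2}. Interpolation with
a reflexive space is not available to us, since it produces reflexive spaces.

The main difficulty is to prove type $2$ for a norm containing suprema over
all the successors of each node. We do this by a chaining argument on trees
(Proposition \ref{upper}), in which these suprema appear only in an error term.
Near orthogonality of the asymptotic sets allows this term to be absorbed. The
type $2$ inequality then supplies all the upper estimates that we need, and
takes the place of the usual analysis of rapidly increasing sequences.

Sections \ref{s1} and \ref{s2} contain the combinatorial and probabilistic
tools. The spaces are defined in Section \ref{s3}, their type and cotype are
estimated in Section \ref{s4}, and the two theorems are proved in Section
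\ref{s5}. The last section concerns the spreading models of $X$.

\subsection*{Notation}
Scalars are real, subspaces are closed and $\nn=\{1,2,\ldots\}$. We write
$c_{00}^+$ for the set of finitely supported non negative sequences and
$\|\cdot\|_2$ for the norm of $\ell^2$. For a sequence $u$ and $E\subseteq\nn$,
$u|_E$ is the restriction of $u$ to $E$. The symbols $u|_{\le L}$ and $u|_{>L}$
have the obvious meaning.

By $(\ee_k)_k$ and $(\gamma_k)_k$ we denote independent random signs and
independent standard Gaussian variables. The $L^4$ norm of a seminorm of a
Gaussian sum is at most an absolute constant times its $L^2$ norm. Also
$\E\|\sum\ee_kx_k\|\le\sqrt{\pi/2}\,\E\|\sum\gamma_kx_k\|$. For these facts,
for type and cotype and for Dvoretzky's theorem we refer to \cite{AK} and
\cite{BL}. The letter $C$ denotes absolute constants and $C_\beta$ denotes
constants depending only on a parameter $\beta$. Their values may change from
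line to line.

\section{Separated families of segments}\label{s1}
This section contains two combinatorial lemmas. The first will be used for the
type of $X$ and the second for its cotype.

\subsection{Definition and basic properties}
Let $\ttt$ be the set of finite sequences in $\nn$, ordered by the initial
segment relation $\sqsubseteq$. Its root is $\emptyset$. For $t\ne\emptyset$
we denote by $t^-$ the immediate predecessor of $t$; we call $t$ a \emph{child}
of $t^-$ and $(t^-,t)$ an \emph{edge}. A \emph{subtree} is a non empty subset
of $\ttt$ closed under initial segments.

\begin{defn}
A segment is a pair $S=(u,v)$ in $\ttt$ with $u\sqsubset v$. We call $u$ its
top and $v$ its end. Its edges are the pairs $(t^-,t)$ with
$u\sqsubset t\sqsubseteq v$, and its vertices are the nodes $w$ with
$u\sqsubseteq w\sqsubset v$. A family of segments is separated if no two of its
members have a common vertex.
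\end{defn}

Note that the end of a segment is not counted as a vertex. We denote by
$S^\circ$ the segment $S$ with its first edge removed; it may be empty.

\begin{rem}\label{trim}
Separated segments have no common edges and have distinct ends. Conversely, if
$S_1,\ldots,S_n$ have no common edges, then $S_1^\circ,\ldots,S_n^\circ$ are
separated. Indeed, if $w$ is a vertex of $S_i^\circ$, then $(w^-,w)$ is an edge
of $S_i$.
\end{rem}

\begin{lem}\label{pierce}
Every finite family $\sss$ of segments has a separated subfamily $\sss'$ such
that each $S\in\sss$ has among its vertices the top of a member of $\sss'$.
\end{lem}
\begin{proof}
Select $S\in\sss$ whose top $u$ has maximal length, discard all segments having
$u$ as a vertex, and repeat. Suppose that a segment $S'$ selected later, with
top $u'$, shares a vertex $w$ with $S$. Then $u'\sqsubseteq u\sqsubseteq w$, so
$u$ is a vertex of $S'$. This is impossible, since $S'$ was not discarded.
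\end{proof}

\subsection{Common refinements}
\begin{lem}\label{refine}
Let $n,\nu\in\nn$, $N=2^\nu$ and $d=\nu+5$. Let $\sss_1,\ldots,\sss_N$ be
separated families with $n$ members each. Then there exist families
$\mathcal P_1,\ldots,\mathcal P_d$ of segments with the following properties.
\begin{enumerate}
\item[(i)] Each $\mathcal P_i$ has at most $4Nn$ members, no two of which have
a common edge.
\item[(ii)] For each $k\le N$, at least $n/2$ members of $\sss_k$ are
concatenations of at most $4d^2$ members of $\bigcup_i\mathcal P_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Take the tops and ends of all the given segments and close this set under
greatest common initial segments. The resulting set $M$ has fewer than $4Nn$
elements and is a rooted tree in the induced order. Each edge of the tree $M$
is a segment of $\ttt$. Since $M$ is closed under greatest common initial
segments, no two of these segments share an edge of $\ttt$. Hence we may work
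with descending paths in $M$.

Put $K=16N$. As long as some component of $M$ has at least $K$ nodes, delete
from it a deepest node having at least $K$ descendants in that component,
itself included. These sets of descendants are pairwise disjoint, so at most
$|M|/K\le n/4$ nodes are deleted. A node is a vertex of at most one member of
$\sss_k$ and the end of at most one. Thus at least $n/2$ members of $\sss_k$
lie inside one of the final components, which have fewer than $K$ nodes.

In each component we use the heavy path decomposition. For each node with
children, call \emph{heavy} one edge leading to a child with the largest number
of descendants. Along any other edge the number of descendants is at least
halved, so a descending path has at most $\log_2K=d-1$ edges which are not
heavy. Partition the edges into maximal heavy paths and single non heavy edges.
A descending path then splits into at most $2d$ parts, each contained in one
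path of the partition.

Number the edges of each path of the partition consecutively, and let
$\mathcal P_i$ consist of all dyadic intervals of $2^{i-1}$ edges in these
paths. Then (i) holds. Each of the above parts is a concatenation of at most
$2d$ dyadic intervals, which gives (ii).
\end{proof}

\section{The variation of random sums}\label{s2}
Here we compare the variation of a random sum of functions on $\ttt$ with the
variations of its terms. For $\varphi:\ttt\setminus\{\emptyset\}\to\rr$ and a
segment $S=(u,v)$, put $\varphi(S)=\sum_{u\sqsubset t\sqsubseteq v}\varphi(t)$.
On an empty segment the value is $0$. Let $\mathcal E$ be the space of all
$\varphi$ with $\sup_S|\varphi(S)|<\infty$.

\begin{defn}
For $\varphi:\ttt\setminus\{\emptyset\}\to\rr$, $s\in\ttt$ and $n\in\nn$ we set
$b_s(\varphi)=\sup\{|\varphi(t)|:t^-=s\}$ and
\[V(n,\varphi)=\sup_{\sss}\Big(\sum_{S\in\sss}\varphi(S)^2\Big)^{1/2},\qquad
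W(n,\varphi)=\sup_F\Big(\sum_{s\in F}b_s(\varphi)^2\Big)^{1/2},\]
where $\sss$ runs over the separated families with at most $n$ members and $F$
over the subsets of $\ttt$ with at most $n$ elements.
\end{defn}
All three quantities are seminorms on $\mathcal E$.

\subsection{The upper estimate}
Let $\varphi_1,\ldots,\varphi_N\in\mathcal E$ and $G=\sum_k\gamma_k\varphi_k$.
Put $\rho(S)=(\sum_k\varphi_k(S)^2)^{1/2}$ and define $V(n,\rho)$ as above,
with $\rho(S)$ in place of $\varphi(S)$. Since $\rho(S)^2=\E\, G(S)^2$, we have
\begin{equation}\label{rho}
V(n,\rho)^2\le\sum_kV(n,\varphi_k)^2\qquad\text{and}\qquad
V(n,\rho)^2\le\E\, V(n,G)^2 .
\end{equation}

\begin{prop}\label{upper}
Let $U_m=V(2^m,\rho)+\|W(2^m,G)\|_{L^2}$. Then for every $l\in\nn$,
\[\|V(2^l,G)\|_{L^2}\le C\sum_{m=1}^\infty\min\{1,2^{(l-m)/4}\}\,U_m .\]
\end{prop}
\begin{proof}
By monotone convergence, we may restrict the supremum defining the left hand
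side to segments in a fixed finite subtree $\ttt'$. Put $\delta_m=2^{-m/2}U_m$
for $m\ge1$ and $\delta_{-1}=\delta_0=U_1$.

\textbf{Step 1.} There exist sets $\{\emptyset\}=M_0\subseteq M_1\subseteq\ldots$,
eventually equal to $\ttt'$, such that $|M_m|\le2^{m+2}$ and, for all $m\geq 0$,
\begin{enumerate}
\item[(a)] $\rho(S)\le\delta_m$ for every segment $S$ in $\ttt'$ with no vertex
in $M_m$;
\item[(b)] $\|b_s(G)\|_{L^2}\le\delta_m$ for every $s\in\ttt'\setminus M_m$.
\end{enumerate}

For $m=0$ these bounds hold for all segments and all nodes. Let $m\ge1$. A
separated family of segments with $\rho(S)>\delta_m$ has fewer than $2^m$
members, since $V(2^m,\rho)\le U_m$. By Lemma \ref{pierce}, some set of fewer
than $2^m$ nodes contains a vertex of every such segment in $\ttt'$. Similarly,
fewer than $2^m$ nodes $s$ satisfy $\|b_s(G)\|_{L^2}>\delta_m$. To obtain $M_m$
we add to $M_{m-1}$ the nodes of $\ttt'$ of these two kinds, and one more node
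of $\ttt'$ if there is any left.

\textbf{Step 2.} We decompose the sums along initial segments. For
$v\in\ttt'\setminus\{\emptyset\}$ and $m\ge0$, let $p_mv$ be the longest
$w\in M_m$ with $w\sqsubset v$, and let $q_mv$ be the child of $p_mv$ satisfying
$q_mv\sqsubseteq v$. Put also $q_{-1}v=\emptyset$, and $q_m\emptyset=\emptyset$
for all $m$. Let $P(v)=\sum_{\emptyset\sqsubset t\sqsubseteq v}G(t)$. Since
$q_mv=v$ for large $m$,
\[P(v)=\sum_{m\ge0}\Delta_m(v),\qquad\text{where}\quad
\Delta_m(v)=P(q_mv)-P(q_{m-1}v).\]
Let $M_{-1}$ be the empty set. Define $z_m(w)=0$ for $w\in M_{m-1}$ and
\[z_m(w)=|P(w)-P(q_{m-1}w)|+b_w(G)\qquad\text{for } w\in M_m\setminus M_{m-1}.\]
The segment from $q_{m-1}w$ to $w$ is empty or has no vertex in $M_{m-1}$. So
Step 1 gives
\begin{equation}\label{zm}
\|z_m(w)\|_{L^4}\le C\delta_{m-1}\qquad(w\in M_m).
\end{equation}
Moreover, for $v\ne\emptyset$,
\begin{equation}\label{delta}
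|\Delta_m(v)|\le z_m(p_mv).
\end{equation}
Indeed, let $w=p_mv$. If $w\in M_{m-1}$, then $q_mv=q_{m-1}v$. Otherwise
$q_{m-1}v=q_{m-1}w$ and $\Delta_m(v)=G(q_mv)+P(w)-P(q_{m-1}w)$, where $q_mv$ is
a child of $w$.

\textbf{Step 3.} We pass to arbitrary segments. For $w\in M_m$ put
$y_m(w)=z_m(w)+z_m(p_mw)$, omitting the second term if $w=\emptyset$. Let
$S=(u,v)$ be a segment in $\ttt'$, so that
$G(S)=\sum_m(\Delta_m(v)-\Delta_m(u))$.

If $S$ has no vertex in $M_m$, then $q_mu=q_mv$ and $q_{m-1}u=q_{m-1}v$, and the
$m$-th term vanishes. Otherwise let $w'$ and $w''$ be the first and the last
vertex of $S$ in $M_m$. Then $p_mv=w''$. Also either $u=\emptyset$, in which
case $\Delta_m(u)=0$, or $p_mu=p_mw'$. By \eqref{delta}, the absolute value of
the $m$-th term is at most $2y_m(w)$ for some vertex $w\in M_m$ of $S$.

For the members of a separated family these vertices are distinct. Hence the
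inequalities of Minkowski and H\"older give
\[V(2^l,G)\le2\sum_{m\ge0}\min\{2^l,|M_m|\}^{1/4}
\Big(\sum_{w\in M_m}y_m(w)^4\Big)^{1/4}.\]
By \eqref{zm}, the $L^4$ norm of the right hand side is at most
\[C\sum_{m\ge0}\min\{2^l,2^m\}^{1/4}\,2^{m/4}\delta_{m-1}
\le C\sum_{m\ge1}\min\{1,2^{(l-m)/4}\}\,U_m.\qedhere\]
\end{proof}

\subsection{The lower estimate}
\begin{prop}\label{lower}
Let $\nu\in\nn$, $N=2^\nu$ and $d=\nu+5$. Let
$\varphi_1,\ldots,\varphi_N\in\mathcal E$ and $R=\sum_k\ee_k\varphi_k$. Then for
every $l\in\nn$,
\[\sum_kV(2^l,\varphi_k)^2\le\sum_{m=0}^l\Big(16d^3\,\E\, V(2^{m+\nu+2},R)^2
+64d^4\sum_kW(2^m,\varphi_k)^2\Big).\]
\end{prop}
\begin{proof}
Let $\alpha(n,\varphi)$ be the supremum of $\min_{S\in\sss}|\varphi(S)|$ over
the separated families $\sss$ with exactly $n$ members. It is non increasing in
$n$. Ordering the members of a separated family by the size of $|\varphi(S)|$,
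we get
\begin{equation}\label{alpha}
V(2^l,\varphi)^2\le\sum_{i=1}^{2^l}\alpha(i,\varphi)^2
\le\sum_{m=0}^l2^m\alpha(2^m,\varphi)^2 .
\end{equation}
Fix $n=2^m$ and separated families $\sss_1,\ldots,\sss_N$ with $n$ members each.
Apply Lemma \ref{refine} and put
$Q(\varphi)=\sum_i\sum_{P\in\mathcal P_i}\varphi(P^\circ)^2$. This is a
quadratic form, and $Q(\varphi)\le d\,V(4Nn,\varphi)^2$ by Remark \ref{trim}.
Therefore
\[\sum_kQ(\varphi_k)=\E\, Q(R)\le d\,\E\, V(4Nn,R)^2 .\]
If $S\in\sss_k$ is the concatenation of $P_1,\ldots,P_r\in\bigcup_i\mathcal P_i$
with $r\le4d^2$, then
\[\varphi_k(S)^2\le8d^2\sum_{j=1}^r\varphi_k(P_j^\circ)^2
+32d^4\max_s b_s(\varphi_k)^2,\]
where $s$ runs over the vertices of $S$. Different members of $\sss_k$ use
different pieces $P_j$ and different vertices. Adding over at least $n/2$ of
them, we obtain
\[\frac n2\min_{S\in\sss_k}\varphi_k(S)^2\le8d^2Q(\varphi_k)+32d^4W(n,\varphi_k)^2.\]
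It remains to sum over $k$, take the supremum over $\sss_1,\ldots,\sss_N$ and
use \eqref{alpha}.
\end{proof}

\section{The space $X$ and its predual}\label{s3}
From now on we fix $q>2$, and $0<\beta\le1/8$ with $q(1-3\beta)>2$. The
construction depends on a further parameter $c>0$. The constants $C_\beta$ never
depend on $c$. We take $c$ so small that the finitely many inequalities of the
form $C_\beta c\le1/4$ used below are satisfied.

\subsection{Asymptotic sets in $\ell^2$}
A subset of the unit sphere of $\ell^2$ is \emph{asymptotic} if it has distance
zero from the unit sphere of every infinite dimensional subspace. We use the
following theorem of Odell and Schlumprecht (\cite[Section 3]{OS1}; see also
\cite[Chapter 13]{BL}). The bound $2^{-\min\{i,j\}}$ is obtained by passing to a
subsequence of their sets.

\begin{thm}\label{OS}
There exist asymptotic subsets $O_j$, $j\in\nn$, of the unit sphere of $\ell^2$
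such that $\langle|v|,|v'|\rangle\le2^{-\min\{i,j\}}$ whenever $v\in O_i$,
$v'\in O_j$ and $i\ne j$.
\end{thm}

Let $A_j$ be the countable set of all $a\in c_{00}^+$ with rational coordinates
which are supported in $[j,\infty)$ and satisfy $a\le|v|$ for some $v\in O_j$.

\begin{lem}\label{sets}
The sets $A_j$ have the following properties.
\begin{enumerate}
\item[(i)] Let $(u_k)_k$ be a block sequence of non zero vectors in $c_{00}^+$,
$j\in\nn$ and $\eta>0$. Then there exist $\lambda\in c_{00}^+$ and $a\in A_j$
with $\|\sum_k\lambda_ku_k\|_2=1$ and $\|a-\sum_k\lambda_ku_k\|_2<\eta$.
\item[(ii)] Let $m\ge0$, $F\subseteq\nn$ with $|F|\le2^m$, and $a_j\in A_j$ for
$j\in F$. Then $\sum_{j\in F}\langle a_j,u\rangle^2\le(m+1)\|u\|_2^2$ for every
$u\in\ell^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Some $v\in O_j$ is within $\eta/2$ of a normalized finite combination $w$ of
those $u_k$ which are supported in $[j,\infty)$. Then $|w|=\sum_k\lambda_ku_k$
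with $\lambda\in c_{00}^+$, and $|w|$ is within $\eta/2$ of the restriction of
$|v|$ to $[j,\infty)$. This restriction lies in the closure of $A_j$.

(ii) The case $m=0$ is clear. For $m\ge1$, the indices $j<m$ contribute at most
$(m-1)\|u\|_2^2$. The Gram matrix of the remaining vectors has non negative
entries and row sums at most $1+2^m2^{-m}$. So these contribute at most
$2\|u\|_2^2$.
\end{proof}

\subsection{The definition of the space $X$}
We regard the elements of $c_{00}$ as functionals on $\rr^\nn$, and denote the
coordinate functionals by $e_l^*$. We shall define $f_t\in c_{00}$ for every
$t\in\ttt\setminus\{\emptyset\}$. At first we treat the $f_t$ as formal symbols,
and for a segment $S=(u,v)$ we write $f_S=\sum_{u\sqsubset t\sqsubseteq v}f_t$.

For $l\in\nn$, let $D_l$ be the set of rational convex combinations of the
expressions
\[\lambda_0e_l^*+c\,2^{-\beta l}\sum_{i=1}^k\lambda_if_{S_i},\]
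where $k\le2^l$, the segments $S_1,\ldots,S_k$ are separated, and the
$\lambda_i$ are rational with $\sum_{i=0}^k\lambda_i^2\le1$. Fix a bijection
$\sigma:\ttt\to\nn$. For $s\in\ttt$, let $\mathcal G_s$ be the set of all
expressions
\[\sum_la(l)h_l,\qquad\text{where } a\in A_{\sigma(s)}\text{ and } h_l\in D_l .\]
This set is countable and each of its members involves finitely many symbols.
So we can assign to the members of $\mathcal G_s$ distinct children $t$ of $s$,
in such a way that $\sigma(t)>\sigma(u)$ for every symbol $f_u$ occurring in the
corresponding expression. By recursion on $\sigma(t)$, we define $f_t\in c_{00}$
to be the value of this expression. If no expression corresponds to $t$, we put
$f_t=0$. From now on $D_l$ and $\mathcal G_s$ denote the resulting subsets of
$c_{00}$. Thus
\begin{equation}\label{children}
\{f_t:t^-=s\}=\mathcal G_s\qquad(s\in\ttt).
\end{equation}

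For $x\in\rr^\nn$ we write $V(n,x)$, $W(n,x)$ and $b_s(x)$ for the quantities
associated with the function $t\mapsto f_t(x)$.

\begin{defn}
The profile of $x\in\rr^\nn$ is the sequence $\pi(x)=(\pi_l(x))_{l\in\nn}$, where
\[\pi_l(x)=\sup_{h\in D_l}h(x)=\big(x(l)^2+c^2\,4^{-\beta l}\,V(2^l,x)^2\big)^{1/2}.\]
We set $\|x\|=\|\pi(x)\|_2$ and $X=\{x\in\rr^\nn:\|x\|<\infty\}$.
\end{defn}

By \eqref{children}, $b_s(x)=\sup\{\langle a,\pi(x)\rangle:a\in A_{\sigma(s)}\}$
for every $x\in X$. Hence Lemma \ref{sets} (ii) gives
\begin{equation}\label{W}
W(2^m,x)\le\sqrt{m+1}\,\|x\|\qquad(x\in X,\ m\ge0).
\end{equation}
Also, for every segment $S$, every $u\in c_{00}$ and all $h_l\in D_l$,
\begin{equation}\label{bounds}
|f_S(x)|\le2^\beta c^{-1}\|x\|\qquad\text{and}\qquad
\Big|\sum_lu(l)h_l(x)\Big|\le\langle|u|,\pi(x)\rangle\le\|u\|_2\|x\| .
\end{equation}

\begin{lem}
The space $X$ contains every finitely supported sequence.
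\end{lem}
\begin{proof}
Let $x$ be the $i$-th unit vector. Let $b_s^r$ and $\pi_l^r$ be the values of
$b_s(x)$ and $\pi_l(x)$ obtained when all $f_t$ with $\sigma(t)>r$ are replaced
by $0$. Put $B_r=\sum_sb_s^r$, so that $B_0=0$. Separated segments have distinct
vertices, and hence $\pi_l^r\le x(l)+c2^{-\beta l}B_r$. If $\sigma(t)\le r+1$,
the expression defining $f_t$ involves only symbols $f_u$ with $\sigma(u)\le r$.
Thus $b_s^{r+1}\le\sum_{l\ge\sigma(s)}\pi_l^r$, and
\[B_{r+1}\le\sum_l l\,\pi_l^r\le i+C_\beta c\,B_r\le i+B_r/4 .\]
So $B_r\le2i$ for all $r$, and $\pi_l(x)\le x(l)+2ic\,2^{-\beta l}$.
\end{proof}

\subsection{The predual of $X$}
Let $Z$ be the closure of $c_{00}$ in $X^*$. The norm of $X$ is a supremum of
functionals from $c_{00}$ and dominates $\|\cdot\|_2$. Hence the natural map
$X\to Z^*$ is isometric, and the unit ball of $X$ is compact for pointwise
convergence. The image of this ball is then weak$^*$ compact and norming for
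$Z$, so it is the whole unit ball of $Z^*$. Thus $X=Z^*$. In particular, $X$ is
an infinite dimensional Banach space.

\begin{prop}\label{separable}
The space $X$ is separable.
\end{prop}
\begin{proof}
Suppose that $\Gamma\subseteq X$ is uncountable and its points are at mutual
distance at least $1$. Passing to an uncountable subset, we may assume that for
some $L$ and all $x,x'\in\Gamma$ we have $\|\pi(x)|_{>L}\|_2\le1/10$ and
$\|x-x'\|_2\le1/10$.

Let $\eta>0$ and $x\in\Gamma$. Since $V(2^l,x)\le c^{-1}2^{\beta l}\|x\|$ and
$\beta<1/2$, a maximal separated family of segments with $|f_S(x)|>\eta$ is
finite. So there is a finite subtree $M$ such that $|f_S(x)|\le\eta$ whenever
$S$ has no vertex in $M$. We can find distinct $x,x'\in\Gamma$ with the same $M$
such that $z=x-x'$ satisfies
$\sum_{t\in M\setminus\{\emptyset\}}|f_t(z)|\le\eta$.

Every segment $S$ consists of a part inside $M$, at most one edge leaving $M$,
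and a part with no vertex in $M$. Hence $|f_S(z)|\le3\eta+b_s(z)$ for some
vertex $s$ of $S$, and so $V(2^l,z)\le W(2^l,z)+3\eta2^{l/2}$. We use this for
$l\le L$, together with \eqref{W}. If $\eta$ was chosen small enough in terms of
$L$, we get
\[\|z\|\le\|\pi(z)|_{>L}\|_2+\|z\|_2+C_\beta c\|z\|+\tfrac1{10}
\le\tfrac4{10}+\tfrac14\|z\| .\]
This contradicts $\|z\|\ge1$.
\end{proof}

\section{Type and cotype of $X$}\label{s4}
We now combine the estimates of Section \ref{s2} with \eqref{W}. In each case
the terms involving $W$ carry the small factor $c$ and are absorbed.

\subsection{The profile of a Gaussian sum}
Let $x_1,\ldots,x_N\in X$ and $G=\sum_k\gamma_kx_k$. Let
$\rho(S)=(\sum_kf_S(x_k)^2)^{1/2}$ and put
\[\Pi_l=\|\pi_l(G)\|_{L^2},\qquad\xi_l=\Big(\sum_kx_k(l)^2\Big)^{1/2},\qquad
r_l=c\,2^{-\beta l}V(2^l,\rho).\]
We also set $\ell(G)=(\E\|G\|^2)^{1/2}=\|\Pi\|_2$. By \eqref{rho},
\begin{equation}\label{r}
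\xi_l^2+r_l^2\le\sum_k\pi_l(x_k)^2\qquad\text{and}\qquad r_l\le\Pi_l\le \ell(G).
\end{equation}

\begin{lem}\label{profile}
For every $l\in\nn$,
\[\Pi_l\le\xi_l+C\sum_{m=1}^\infty2^{-\beta|l-m|}r_m
+C_\beta c\,2^{-3\beta l/4}\ell(G).\]
\end{lem}
\begin{proof}
We have $\Pi_l\le\xi_l+c2^{-\beta l}\|V(2^l,G)\|_{L^2}$. Since $\beta\le1/8$, we
also have $2^{\beta(m-l)}\min\{1,2^{(l-m)/4}\}\le2^{-\beta|l-m|}$. Proposition
\ref{upper} and \eqref{W} therefore yield
\[\Pi_l\le\xi_l+C\sum_m2^{-\beta|l-m|}
\big(r_m+c\,2^{-\beta m}\sqrt{m+1}\,\ell(G)\big).\]
For the last term use $2^{-\beta|l-m|}\le2^{-3\beta(l-m)/4}$.
\end{proof}

The next lemma says that a Gaussian sum with small weak variance has a fixed
proportion of its profile far out. We write
$\mathrm w(G)=\sup\{\|\sum_k\lambda_kx_k\|:\|\lambda\|_2\le1\}$.

\begin{lem}\label{late}
For every $L\in\nn$ there exists $\kappa_L>0$ such that
$\|\Pi|_{>L}\|_2\ge \ell(G)/2$ for every Gaussian sum $G$ in $X$ with
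$\mathrm w(G)\le\kappa_L\ell(G)$.
\end{lem}
\begin{proof}
Assume that $\ell(G)=1$ and $\mathrm w(G)\le\kappa$. Then $\xi_l\le\kappa$. By
\eqref{bounds}, $\rho(S)\le2^\beta c^{-1}\kappa$ for all $S$. Together with
\eqref{r}, this gives $r_m\le\min\{1,2^{m/2}\kappa\}$. By Lemma \ref{profile},
\[\|\Pi|_{\le L}\|_2\le\sum_{l\le L}\Big(\kappa
+C\sum_m2^{-\beta|l-m|}\min\{1,2^{m/2}\kappa\}\Big)+C_\beta c .\]
The last term is at most $1/4$, and the first tends to $0$ with $\kappa$. Hence
$\|\Pi|_{\le L}\|_2\le1/2$ for small $\kappa$.
\end{proof}

\subsection{The type of $X$}
To treat quotients we need type $2$ uniformly for a family of equivalent norms.
For $L,l\in\nn$ put
\[\omega_L(l)=2^{-\beta\max\{L-l,0\}/2},\qquad
\|x\|_{(L)}=\|\omega_L\,\pi(x)\|_2 .\]
Then $\|\cdot\|_{(1)}=\|\cdot\|$, and
\begin{equation}\label{omega}
2^{-\beta L/2}\le\omega_L(l)\le\min\{1,2^{\beta(l-L)/2}\},\qquad
\omega_L(l)\le2^{\beta|l-m|/2}\omega_L(m).
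\end{equation}

\begin{prop}\label{type}
There exists $T\geq 1$, depending only on $\beta$, such that for every
$L\in\nn$ and all $x_1,\ldots,x_N\in X$,
\[\E\Big\|\sum_k\gamma_kx_k\Big\|_{(L)}^2\le T^2\sum_k\|x_k\|_{(L)}^2 .\]
In particular, $X$ has type $2$.
\end{prop}
\begin{proof}
The left hand side equals $\|\omega_L\Pi\|_2^2$. Multiply the inequality of
Lemma \ref{profile} by $\omega_L(l)$ and take $\ell^2$ norms. By \eqref{omega}
and Young's inequality for the kernel $2^{-\beta|l-m|/2}$,
\[\|\omega_L\Pi\|_2\le\|\omega_L\xi\|_2+C_\beta\|\omega_Lr\|_2
+C_\beta c\,2^{-\beta L/2}\|\Pi\|_2 .\]
By \eqref{omega} again, the last term is at most $\frac14\|\omega_L\Pi\|_2$. By
\eqref{r}, the other two add up to at most
$C_\beta(\sum_k\|x_k\|_{(L)}^2)^{1/2}$.
\end{proof}

\subsection{The cotype of $X$}
\begin{prop}\label{cotype}
The space $X$ has cotype $q$.
\end{prop}
\begin{proof}
Let $N=2^\nu$, $d=\nu+5$, $x_1,\ldots,x_N\in X$ and $R=\sum_k\ee_kx_k$. Multiply
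the inequality of Proposition \ref{lower} by $c^24^{-\beta l}$ and sum over $l$.
Using \eqref{W} and $\sum_k\|x_k\|_2^2=\E\|R\|_2^2$, we get
\[\sum_k\|x_k\|^2\le C_\beta d^3N^{2\beta}\,\E\|R\|^2
+C_\beta c^2d^4\sum_k\|x_k\|^2 .\]
Fix $N$, depending only on $\beta$, such that $2C_\beta d^3\le N^\beta$. Then
$d$ also depends only on $\beta$, and the last term is absorbed by the choice of
$c$. Thus $\sum_k\|x_k\|^2\le N^{3\beta}\E\|R\|^2$ for any $N$ vectors in $X$.

Splitting $N^j$ vectors into $N$ groups and using induction, we obtain the same
inequality for $N^j$ vectors with constant $N^{3\beta j}$. So it holds for any
$n$ vectors with constant $(Nn)^{3\beta}$. Now let $(x_k)_k$ be any finite
sequence, ordered so that the norms decrease. Then
\[n\|x_n\|^2\le(Nn)^{3\beta}\,\E\Big\|\sum_{k\le n}\ee_kx_k\Big\|^2
\le(Nn)^{3\beta}\,\E\Big\|\sum_k\ee_kx_k\Big\|^2 .\]
The result follows, since $\sum_nn^{-q(1-3\beta)/2}<\infty$.
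\end{proof}

\section{Subspaces and quotients}\label{s5}
\subsection{The main results}
Both theorems of the introduction follow from a single statement.

\begin{thm}\label{main}
Let $H$ be a subspace of $Z$. Then every infinite dimensional subspace of $H^*$
has non separable dual.
\end{thm}

We first derive its consequences.

\begin{proof}[Proof of Theorem \ref{thmA}]
Combine Propositions \ref{separable}, \ref{type} and \ref{cotype} with Theorem
\ref{main} for $H=Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $q=p/(p-1)$. Since $X$ has type $2$, its dual has cotype $2$. Since $X$ has
non trivial type and cotype $q$, its dual has type $p$ by Pisier's $K$-convexity
theorem \cite{P}. Both properties pass to $Z\subseteq X^*$, and $Z^*=X$ is
separable.

Let $E$ be an infinite dimensional quotient of a subspace $H$ of $Z$. Then $E^*$
is a subspace of $H^*$. So $E^*$ is separable, while $E^{**}$ is not, by Theorem
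\ref{main}. In particular $E$ is not reflexive.

Suppose that $E$ has the point of continuity property. By \cite{GhM} it contains
a boundedly complete basic sequence. The span of this sequence is isomorphic to
a dual space $F^*$, and $F^{**}$ is separable because $E^*$ is. By \cite{JR},
separability of $F^{**}$ implies that $F^*$ has an infinite dimensional
reflexive subspace. This is a contradiction, since every subspace of $E$ is
again a quotient of a subspace of $Z$.
\end{proof}

\begin{cor}
For every $q>2$ there exists a hereditarily indecomposable space with a Schauder
basis, of type $2$ and cotype $q$, which has no infinite dimensional reflexive
subspace.
\end{cor}
\begin{proof}
The space $X$ contains neither $c_0$ nor $\ell^1$. By James' theorem, an
unconditional basic sequence in $X$ would span a reflexive space. So there is no
such sequence, and Gowers' dichotomy \cite{G2} gives the required subspace of
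$X$.
\end{proof}

\subsection{Pairs of vectors and functionals}
We fix a subspace $H$ of $Z$ and identify $H^*$ with $X/H^\perp$. A subspace $Y$
of $X$ will be called \emph{large} if $H^\perp\subseteq Y$ and $Y/H^\perp$ is
infinite dimensional.

Let $B_L$ be the norm closure in $Z$ of the set
\[\Big\{\sum_lu(l)h_l:\ u\in c_{00}^+,\ \|u/\omega_L\|_2\le1,\ h_l\in D_l\Big\}.\]
Each $D_l$ is symmetric and closed under rational convex combinations, so $B_L$
is symmetric and convex. Moreover $\sup_{g\in B_L}g(x)=\|x\|_{(L)}$ for every
$x\in X$. Thus $B_L$ is the unit ball of an equivalent norm on $Z$ whose dual
norm is $\|\cdot\|_{(L)}$. By the Hahn--Banach theorem,
\begin{equation}\label{quot}
|x|_L:=\inf_{z\in H^\perp}\|x+z\|_{(L)}=\sup_{g\in H\cap B_L}g(x).
\end{equation}

\begin{lem}\label{pairs}
Let $\theta_0=1/(7T)$. For every large $Y$ and every $L\in\nn$ there exist
$y\in Y$ and $g\in H\cap B_L$ with $\|y\|=1$ and $g(y)\ge\theta_0$.
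\end{lem}
\begin{proof}
Let $n\in\nn$. Apply Dvoretzky's theorem to $(Y/H^\perp,|\cdot|_L)$ and lift the
resulting vectors one at a time. This gives $x_1,\ldots,x_{2n}\in Y$ with
$\|x_k\|_{(L)}\le2$ such that the map $J\lambda=\sum_k\lambda_kx_k$ satisfies
$|J\lambda|_L\ge\|\lambda\|_2$ on $\rr^{2n}$.

Choose an orthonormal basis $v_1,\ldots,v_{2n}$ of $\rr^{2n}$ so that $v_i$
maximizes $\|Jv\|$ among the unit vectors orthogonal to $v_1,\ldots,v_{i-1}$. By
rotation invariance and Proposition \ref{type},
\begin{equation}\label{lift}
\E\Big\|\sum_{i=1}^{2n}\gamma_iJv_i\Big\|_{(L)}^2\le9T^2n .
\end{equation}
Let $G=\sum_{i>n}\gamma_iJv_i$. Then
$n\le\E|G|_L^2\le\E\|G\|_{(L)}^2\le9T^2n$, and in particular
$\ell(G)\ge\sqrt n$. By Proposition \ref{cotype}, \eqref{omega} and
\eqref{lift},
\[\mathrm w(G)=\|Jv_{n+1}\|\le n^{-1/q}\Big(\sum_{i=1}^{2n}\|Jv_i\|^q\Big)^{1/q}
\le K n^{1/2-1/q},\]
where $K$ does not depend on $n$. So for large $n$ Lemma \ref{late} applies, and
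\[\E\|G\|^2\le4\|\Pi|_{>L}\|_2^2\le4\,\E\|G\|_{(L)}^2\le36T^2\,\E|G|_L^2 .\]
Hence some non zero $y\in Y$ satisfies $\|y\|\le6T|y|_L$. We normalize $y$ and
apply \eqref{quot}.
\end{proof}

Next we show that the functional can be chosen near a child of any prescribed
node.

\begin{prop}\label{exact}
Let $\theta=\theta_0/(8T)$. Let $Y$ be large, $s\in\ttt$, $F$ a finite subset of
the unit ball of $X$ and $\eta>0$. Then there exist a child $t$ of $s$, $g\in H$
and $y\in Y$ such that
\[\|y\|=1,\qquad g(y)\ge\theta,\qquad\|g-f_t\|\le\eta,\qquad
|g(z)|\le\eta\ \text{ for all }z\in F.\]
\end{prop}
\begin{proof}
We may assume that $\eta\le\theta$. Put $\eta_k=2^{-k}\theta_0\eta/8$ and choose
$m_0$ such that $\|\pi(z)|_{>m_0}\|_2\le\eta/2$ for all $z\in F$. We construct
$m_0<m_1<\ldots$, unit vectors $y_k\in Y$, functionals $g_k\in H$, vectors
$u_k\in c_{00}^+$ supported in $I_k=(m_{k-1},m_k]$, and $h_l\in D_l$ for
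$l\in I_k$, such that
\[g_k(y_k)\ge\theta_0,\qquad\|u_k\|_2\le1,\qquad\|g_k-g_k'\|\le\eta_k,
\quad\text{where } g_k'=\sum_{l\in I_k}u_k(l)h_l .\]
Given $m_{k-1}$, take $L$ with $\omega_L(m_{k-1})\le\eta_k/2$, and let $y_k$ and
$g_k$ be given by Lemma \ref{pairs}. Approximate $g_k$ within $\eta_k/2$ by
$\sum_lu(l)h_l$, where $u\in c_{00}^+$ and $\|u/\omega_L\|_2\le1$. Then
$\|u|_{\le m_{k-1}}\|_2\le\eta_k/2$. By \eqref{bounds}, we may take
$u_k=u|_{>m_{k-1}}$, and any $m_k>m_{k-1}$ beyond its support. Note that
\[\theta_0/2\le g_k'(y_k)\le\|u_k\|_2\le1 .\]

By Lemma \ref{sets} (i) there exist $\lambda\in c_{00}^+$ and
$a\in A_{\sigma(s)}$ with $\|\sum_k\lambda_ku_k\|_2=1$ and
$\|a-\sum_k\lambda_ku_k\|_2<\eta/4$. Then $1\le\|\lambda\|_2\le2/\theta_0$.
Consider the random sums
\[x=\sum_k\ee_k\lambda_ky_k,\qquad g'=\sum_k\ee_k\lambda_kg_k',\qquad
g=\sum_k\ee_k\lambda_kg_k .\]
We have $\E\,g'(x)=\sum_k\lambda_k^2g_k'(y_k)\ge\theta_0\|\lambda\|_2^2/2$. By
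Proposition \ref{type}, $\E\|x\|<2T\|\lambda\|_2\le2T\|\lambda\|_2^2$. So we can
fix signs for which $g'(x)>2\theta\|x\|$. Put $y=x/\|x\|$. Since
$\|g-g'\|\le(2/\theta_0)\sum_k\eta_k\le\eta/4$, we get $g(y)\ge\theta$.

Each $D_l$ is symmetric and contains $0$. Hence the functional
$\sum_k\sum_{l\in I_k}a(l)\ee_kh_l$ belongs to $\mathcal G_s$. By
\eqref{children} it equals $f_t$ for some child $t$ of $s$. By \eqref{bounds},
$\|f_t-g'\|\le\eta/4$, and so $\|f_t-g\|\le\eta/2$. Finally, for $z\in F$,
\[|g(z)|\le|f_t(z)|+\eta/2\le\|\pi(z)|_{>m_0}\|_2+\eta/2\le\eta.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
An infinite dimensional subspace of $H^*$ has the form $Y/H^\perp$ with $Y$
large. Enumerate the non empty finite sequences of zeros and ones as
$\alpha_1,\alpha_2,\ldots$, in order of non decreasing length. Put
$\eta_n=2^{-n}\theta/8$ and $t_\emptyset=\emptyset$. We choose inductively a
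child $t_{\alpha_n}$ of $t_{\alpha_n^-}$, a functional $g_n\in H$ and a unit
vector $y_n\in Y$ such that
\begin{enumerate}
\item[(i)] $g_n(y_n)\ge\theta$ and $\|g_n-f_{t_{\alpha_n}}\|\le\eta_n$;
\item[(ii)] $g_m(y_n)=0$ and $|g_n(y_m)|\le\eta_n$ for every $m<n$.
\end{enumerate}
This is done by applying Proposition \ref{exact} to the large subspace
$Y\cap\bigcap_{m<n}\ker g_m$, the node $t_{\alpha_n^-}$ and the set
$\{y_1,\ldots,y_{n-1}\}$.

For $\zeta\in\{0,1\}^\nn$, let $N_\zeta$ be the set of those $n$ for which
$\alpha_n$ is an initial segment of $\zeta$. The nodes $t_{\alpha_n}$,
$n\in N_\zeta$, form a branch of $\ttt$. By (i) and \eqref{bounds}, the partial
sums of $\sum_{n\in N_\zeta}g_n$ have norm at most $2^\beta c^{-1}+\theta/8$.
Let $\Phi_\zeta$ be a weak$^*$ cluster point of these sums in $(Y/H^\perp)^*$.
By (i) and (ii),
\[\Phi_\zeta(y_m)\ge7\theta/8\quad\text{if } m\in N_\zeta,\qquad
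|\Phi_\zeta(y_m)|\le\theta/8\quad\text{if } m\notin N_\zeta .\]
Hence $\|\Phi_\zeta-\Phi_{\zeta'}\|\ge3\theta/4$ whenever $\zeta\ne\zeta'$, and
$(Y/H^\perp)^*$ is not separable. \qed

\section{The spreading models of $X$}\label{s6}
We end by comparing the subspaces of $X$ with its asymptotic structure. As in
\cite{AKT}, $\mathcal{SM}_k^{wrc}(X)$ denotes the set of $k$-spreading models
generated by weakly relatively compact $k$-sequences in $X$.

\begin{prop}
Let $Y$ be an infinite dimensional subspace of $X$.
\begin{enumerate}
\item[(i)] For every $k\in\nn$, each non trivial member of
$\mathcal{SM}_k^{wrc}(X)$ generates a superreflexive space.
\item[(ii)] $Y$ admits a spreading model equivalent to the usual basis of
$\ell^2$.
\item[(iii)] $Y$ admits a conditional Schauder basic spreading model which
generates a non reflexive space. Hence this spreading model belongs to none of
the sets $\mathcal{SM}_k^{wrc}(X)$.
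\end{enumerate}
\end{prop}
\begin{proof}
The space generated by a non trivial $k$-spreading model of $X$ is finitely
representable in $X$, so it has type $2$.

(i) By \cite[Section 6]{AKT}, the space generated by a non trivial member of
$\mathcal{SM}_k^{wrc}(X)$ has an unconditional basis. A space with an
unconditional basis and non trivial type is superreflexive
\cite[Section 1.f]{LT}.

(ii) By Dvoretzky's theorem, $Y$ contains Gaussian sums with
$\mathrm w(G)/\ell(G)$ arbitrarily small. Lemma \ref{late} then gives unit
vectors $y_k\in Y$ and successive finite intervals $I_k$ with
$\|\pi(y_k)|_{I_k}\|_2\ge1/3$ and $\|\pi(y_j)|_{I_k}\|_2\le1/6$ for $j<k$. Since
$X$ does not contain $\ell^1$, we may assume that $(y_k)_k$ is weakly Cauchy.
The sequence $z_k=y_{2k}-y_{2k-1}$ is then weakly null, and
$\|\pi(z_k)|_{I_{2k}}\|_2\ge1/6$. For $\lambda\in c_{00}$ we have
$\E\,\pi_l(\sum_j\ee_j\lambda_jz_j)^2\ge\lambda_k^2\pi_l(z_k)^2$ for all $l$ and
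$k$. Summing over $l\in I_{2k}$ and over $k$, we get
$\E\|\sum_k\ee_k\lambda_kz_k\|^2\ge\|\lambda\|_2^2/36$. Type $2$ gives the
reverse estimate. Every spreading model of $(z_k)_k$ is unconditional, and so
it is equivalent to the usual basis of $\ell^2$.

(iii) Since $Y$ is not reflexive, it contains a bounded basic sequence
$(x_n)_n$ on which some functional is constantly $1$. Let $(e_n)_n$ be a
spreading model of $(x_n)_n$. It is Schauder basic, and
$\sum a_ne_n\mapsto\sum a_n$ is bounded on its span. So it is not weakly null
and its span is not reflexive. If it were unconditional it would be equivalent
to the usual basis of $\ell^1$, which type $2$ excludes.
\end{proof}

\end{document}
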